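\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}

\title[Cantor Spectrum for $C^1$ Quasi-Periodic Operators]{Cantor Spectrum for $C^1$ Quasi-Periodic Schr\"odinger Operators with Positive Lyapunov Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that for every irrational frequency and every $C^1$ sampling function, the Lyapunov exponent of a one-frequency quasi-periodic Schr\"odinger operator vanishes on the interior of the spectrum. Thus the spectrum is a Cantor set whenever the Lyapunov exponent is positive, a conclusion previously available in this generality only for analytic sampling functions. The regularity assumption is sharp: we construct Lipschitz examples whose spectrum contains an interval on which the Lyapunov exponent is almost everywhere positive. As an application, at every irrational frequency, uniform hyperbolicity is dense among Schr\"odinger cocycles and Cantor spectrum is generic in each $C^r$ topology, $1\le r\le\infty$.
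\end{abstract}

\maketitle

\section{Introduction}

When can the spectrum of a one-frequency quasi-periodic Schr\"odinger operator contain an interval? The first aperiodic examples were found by Avila, Damanik and Zhang \cite{ADZ}. Their sampling functions are continuous. Their density of states measures are singular, so the Lyapunov exponent is positive almost everywhere on the interval.

For analytic sampling functions this cannot happen. Cantor spectrum for the almost Mathieu operator at all irrational frequencies is the Ten Martini Problem, whose solution was completed by Avila and Jitomirskaya \cite{AJ}. For general analytic sampling functions, Goldstein and Schlag \cite{GS} proved that gaps are dense in the region of positive Lyapunov exponent for almost every frequency. Very recently, Ge, Jitomirskaya and You \cite{GJY1, GJY2} obtained this for all irrational frequencies, and Han, Schlag and Yang \cite{HSY} gave another proof for Diophantine ones.

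Much less is known between the continuous and the analytic category. Cantor spectrum has been proved for $C^2$ sampling functions shaped like the cosine, at large coupling and Diophantine frequency; see Sinai \cite{Si}, Wang and Zhang \cite{WZ}, and Forman and VandenBoom \cite{FV}. The general analytic results depend on complexifying the phase, which is not possible for smooth functions. Indeed, some basic conclusions of the analytic theory, such as continuity of the Lyapunov exponent, are false in $C^\infty$ \cite{WY}.

We will determine where the transition between the two kinds of behavior takes place. If the sampling function is $C^1$, then the Lyapunov exponent vanishes on every open interval contained in the spectrum (Theorem~\ref{t.main}). There is no condition on the irrational frequency, on the coupling, or on the shape of the function. On the other hand, the statement is false for Lipschitz sampling functions (Theorem~\ref{t.lip}).

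Theorem~\ref{t.main} also settles the generic behavior in the smooth category. Avila, Bochi and Damanik \cite{ABD} showed that uniform hyperbolicity is dense among continuous Schr\"odinger cocycles over an irrational rotation, so that Cantor spectrum is $C^0$-generic. We obtain both statements in $C^r$ for every $1\le r\le\infty$. Along the way we show that for Lipschitz sampling functions, the density of states measure is singular if and only if the spectrum has zero measure. By \cite{ADZ}, these two properties differ for continuous ones.

The idea that gaps come from resonances between eigenvalue curves of opposite slopes goes back to \cite{Si, GS}. In \cite{HSY}, such a resonance is played against the Lipschitz continuity of the integrated density of states on a hypothetical spectral interval, which is deduced there from analyticity. The only regularity of the integrated density of states that we use is that a monotone function is differentiable almost everywhere. We rescale the operator at a point of differentiability, and show that a resonance lowers the derivative by a definite amount at nearby energies.

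Section~\ref{sec.2} fixes notation and lists the results we quote. Section~\ref{sec.3} treats $C^1$ sampling functions, and Section~\ref{sec.4} contains the Lipschitz examples.

\section{Preliminaries}\label{sec.2}

General references for this section are \cite{DF, Ka}. Let $\T=\R/\Z$, $\alpha\in\T$ and $f\in C(\T,\R)$. For $x\in\T$, define
$$
[H_x\psi](n)=\psi(n+1)+\psi(n-1)+f(x+n\alpha)\psi(n)
$$
in $\ell^2(\Z)$, and put $\Sigma=\bigcup_x\sigma(H_x)$. Let $\Phi_n(E,x)$ be the $n$-step transfer matrix. We have $E\notin\Sigma$ if and only if the transfer matrix cocycle is uniformly hyperbolic, and this is an open condition on $(E,\alpha,f)$; see \cite{J} and \cite[Section~4]{ADZ}.

Until Section~\ref{sec.4}, $\alpha$ is irrational, so that $\sigma(H_x)=\Sigma$ for all $x$. We write $X(n,m)$ for the matrix elements of an operator $X$. The density of states measure $dN$ and the Lyapunov exponent $L$ are given by
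$$
\int\varphi\,dN=\int_\T\varphi(H_x)(0,0)\,dx,\qquad L(z)=\lim_{n\to\infty}\frac1n\int_\T\log\|\Phi_n(z,x)\|\,dx.
$$
The distribution function $N$ is continuous and $\Sigma$ is the support of $dN$. In particular, $\Sigma$ has no isolated points.

For an interval $\Lambda\subset\Z$, let $H_{x,\Lambda}$ be the restriction of $H_x$ to $\Lambda$. If $\Lambda$ is finite, let $N_\Lambda(x,E)$ be the number of its eigenvalues in $(-\infty,E]$, and let $P_\Lambda(x,z)=\det(H_{x,\Lambda}-z)$. Removing a bond is a perturbation with one positive and one negative eigenvalue. Hence, for adjacent intervals $\Lambda,\Lambda'$,
\begin{equation}\label{e.cut}
|N_{\Lambda\cup\Lambda'}-N_\Lambda-N_{\Lambda'}|\le1,\qquad\text{and so}\qquad\Big|\int_\T N_\Lambda(x,E)\,dx-|\Lambda|N(E)\Big|\le1.
\end{equation}
The next statement combines the Thouless formula with unique ergodicity.

\begin{prop}\label{p.thouless}
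We have $L(z)=\int\log|t-z|\,dN(t)$. Thus $L$ is upper semicontinuous, and $L(E+i\eta)\downarrow L(E)$ as $\eta\downarrow0$. As $|\Lambda|\to\infty$, $|\Lambda|^{-1}\log|P_\Lambda(x,z)|\to L(z)$, uniformly in $x$ and locally uniformly in $z\in\C\setminus\R$.
\end{prop}

We need two facts from Kotani theory \cite{Ko, S, DS}, and a theorem of Avila \cite{A}.

\begin{prop}\label{p.kotani}
{\rm (a)} If $L=0$ almost everywhere on an open interval $I$, then $L=0$ on all of $I$, and for almost every $x$ the spectrum of $H_x$ in $I$ is purely absolutely continuous.

{\rm (b)} For almost every $E$ with $L(E)=0$, we have $\sup_n\int_\T\|\Phi_n(E,x)\|\,dx<\infty$.
\end{prop}

\begin{prop}\label{p.avila}
For every $E\in\R$ and $1\le r\le\infty$, the set of $f$ with $L(E)>0$ is dense in $C^r(\T,\R)$.
\end{prop}

We also use Rellich's theorem: the eigenvalues of a real-analytic family of symmetric matrices on an interval can be enumerated by real-analytic functions. The derivatives of those passing through a given eigenvalue are the eigenvalues of the derivative of the family, compressed to the eigenspace.

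By a \emph{denominator} we mean the denominator $q$ of a continued fraction approximant $p/q$ of $\alpha$. If $q^+$ is the next one, then $(q+q^+)^{-1}<|q\alpha-p|<1/q^+$. The points $j\alpha$, $0\le j<q$, are $2/q$-dense in $\T$, and their mutual distances exceed $1/(2q)$.

\section{Continuously Differentiable Sampling Functions}\label{sec.3}

\subsection{Statement of the Result and Discussion}

\begin{theorem}\label{t.main}
Let $\alpha$ be irrational and $f\in C^1(\T,\R)$. Then $L$ vanishes on the interior of $\Sigma$, and for almost every $x$ the spectrum of $H_x$ is purely absolutely continuous there. In particular, $\Sigma$ is a Cantor set if $L>0$ on a dense subset of $\Sigma$, or if there is no absolutely continuous spectrum.
\end{theorem}

Intervals on which $L=0$ do occur. Constant $f$ is the trivial example, and non-constant analytic examples have been announced by Argentieri and Avila, as reported in \cite{GJY1}.

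\begin{corollary}\label{c.generic}
Let $\alpha$ be irrational and $1\le r\le\infty$. For every $E$, the set of $f$ for which the cocycle at energy $E$ is uniformly hyperbolic is open and dense in $C^r(\T,\R)$. For generic $f\in C^r(\T,\R)$, $\Sigma$ is a Cantor set.
\end{corollary}

\begin{proof}
By Proposition~\ref{p.avila}, we can perturb $f$ so that $L(E)>0$. By Theorem~\ref{t.main}, $E$ is then not an interior point of $\Sigma$, and adding a suitable arbitrarily small constant to $f$ gives $E\notin\Sigma$. For the second claim, intersect over rational $E$.
\end{proof}

Here is the idea of the proof of Theorem~\ref{t.main}. Suppose that $L(E_0)>0$ and $N'(E_0)=\rho>0$, and let the energy and the phase vary by $O(1/q)$, where $q$ is a large denominator. The eigenfunctions in this window are concentrated on $o(q)$ sites. Since $f$ is almost linear at this scale, the rescaled eigenvalues converge to analytic functions of the rescaled phase. A curve of slope $s$ contributes $1/|s|$ to $\rho$, so the curves have no critical points. Both signs of the slope occur, and at a well-chosen scale there are two curves of opposite slopes whose eigenfunctions are only $o(q)$ sites apart. Their crossing is avoided at a resolution $e^{-o(q)}$, which is much coarser than the interaction with distant sites. This lowers $N'$ by a definite amount somewhere near $E_0$. Inside a spectral interval the step could be repeated forever, which is absurd.

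\begin{defi}
An energy $E_0$ is \emph{regular} if it is a Lebesgue density point of a compact set $K$ such that $L>0$ on $K$, the difference quotients $(N(E+t)-N(E))/t$ converge to a finite limit $N'(E)$ uniformly in $E\in K$, and $L|_K$ and $N'|_K$ are continuous.
\end{defi}

By the theorems of Lebesgue, Egorov and Lusin, almost every energy with $L>0$ is regular. The step just described is the following.

\begin{prop}\label{p.descent}
For every $B\ge1$ there is $\kappa>0$ with the following property. If $\|f'\|_\infty\le B$ and $E_0$ is regular with $0<N'(E_0)\le B$, then every neighborhood of $E_0$ contains a regular energy $E_1$ with $N'(E_1)\le N'(E_0)-\kappa/2$.
\end{prop}

\subsection{Counting Eigenvalues at the Denominators}

In the next two lemmas, $f$ need only be Lipschitz, with constant $B$. Eigenvalue counting at the denominators was used for monotone potentials in \cite{JK}, and the cutoff argument in Lemma~\ref{l.lower} is that of \cite{AMS}.

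\begin{lemma}\label{l.count}
If $|\Lambda|=q$ is a denominator, then for all $x$ and $E$,
$$
qN(E-3B/q)-3\le N_\Lambda(x,E)\le qN(E+3B/q)+3.
$$
\end{lemma}

\begin{proof}
Given $x,x'$, choose $0\le j<q$ with $x+j\alpha$ within $2/q$ of $x'$. Up to translation, $H_{x',[0,q)}$ is within $2B/q$ of $H_{x,[j,j+q)}$, and $H_{x,[q,q+j)}$ is within $B/q$ of $H_{x,[0,j)}$. Cutting one bond and inserting another, we get
$$
N_{[0,q)}(x',E)\le N_{[0,q)}(x,E+3B/q)+2.
$$
Now integrate in $x$ or in $x'$ and use \eqref{e.cut}.
\end{proof}

\begin{lemma}\label{l.lower}
There is $c=c(B)>0$ such that $N'(E)\ge c$ at every $E\in\Sigma$ at which $N$ is differentiable.
\end{lemma}

\begin{proof}
Let $q$ be a large denominator, and take a unit vector $u$ with $\|(H_0-E)u\|\le1/q$. If $\chi_j$, $j\in\Z$, are the translates of a tent function supported on $q$ sites, then
$$
\sum_j\|(H_0-E)\chi_ju\|^2\le Cq^{-2}\sum_j\|\chi_ju\|^2 .
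$$
So there is a unit vector $\psi$, supported in an interval $\Lambda$ of length $q$, with $\|(H_x-E)\psi\|\le C_1/q$ for all $|x|\le1/(4q)$, where $C_1=C_1(B)$. For these $x$ and $J=[E-2C_1/q,E+2C_1/q]$,
$$
\sum_{n\in\Lambda}1_J(H_{x+n\alpha})(0,0)\ge\langle\psi,1_J(H_x)\psi\rangle\ge\tfrac34 .
$$
The arcs $n\alpha+[-1/(4q),1/(4q)]$, $n\in\Lambda$, are disjoint. Integrating gives $dN(J)\ge3/(8q)$.
\end{proof}

\begin{corollary}
If $f$ is Lipschitz, then $dN$ is singular if and only if $\Sigma$ has zero Lebesgue measure.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{t.main}, assuming Proposition~\ref{p.descent}]
Let $I\subset\Sigma$ be an open interval. By Proposition~\ref{p.kotani}(a), it suffices to show that $I$ contains no regular energy. If $E_0\in I$ is regular, take $B=\max\{1,\|f'\|_\infty,N'(E_0)\}$. By Lemma~\ref{l.lower}, $N'>0$ at all regular energies in $I$. So Proposition~\ref{p.descent} can be applied indefinitely, and it gives $E_n\in I$ with $0<N'(E_n)\le B-n\kappa/2$ for all $n$, a contradiction.
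\end{proof}

The rest of this section proves Proposition~\ref{p.descent}.

\subsection{Almost Linear Families of Matrices}

All families of matrices below are real symmetric and $C^1$ in the parameter. Let $A_k(y)$, $|y|\le1$, be families whose sizes may depend on $k$. Assume that $\|A_k'\|$ is uniformly bounded, that $\sup_y\|A_k'(y)-A_k'(0)\|\to0$, and that for some $d>0$ the eigenvalues of $A_k(0)$ in $(-d,d)$ tend to $0$. For small $|y|$ and large $k$, $A_k(y)$ then has no eigenvalue with modulus in $[d/4,3d/4]$. Its spectral projection $\Pi_k(y)$ for $(-d/2,d/2)$ is a contour integral over $|z|=d/2$, so $\|\Pi_k'\|\le C$.

\begin{lemma}\label{l.red}
In this situation, let $U_k$ be isometries defined on $\R^r$ such that $\|\Pi_k(0)U_k-U_k\|\to0$ and $U_k^*A_k'(0)U_k\to S$. For small $\delta>0$, large $k$ and $|y|\le\delta$, put
$$
V_k=\Pi_kU_k(U_k^*\Pi_kU_k)^{-1/2},\qquad M_k=V_k^*A_kV_k .
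$$
Then $V_k(y)$ is an isometry into the range of $\Pi_k(y)$, and uniformly in $y$,
\begin{equation}\label{e.red}
\|V_k(y)-U_k\|+\|M_k(y)\|+\|M_k'(y)-S\|\le C|y|+o(1).
\end{equation}
A subsequence of $M_k$ converges uniformly to a real-analytic family $M$ with $M(0)=0$ and $M'(0)=S$.
\end{lemma}

\begin{proof}
We have $\|V_k'\|\le C$, $\|V_k(0)-U_k\|\to0$, and $\|A_kV_k\|\le C|y|+o(1)$. Since
$$
M_k'=V_k^*A_k'V_k+(V_k')^*A_kV_k+(A_kV_k)^*V_k',
$$
\eqref{e.red} follows. Replacing $A_k(y)$ by $A_k(0)+yA_k'(0)$ changes the contour integrals for $\Pi_k$ and $A_k\Pi_k$, and hence $M_k$, by $o(1)$. After this replacement, $M_k$ is holomorphic and uniformly bounded in a fixed complex disc, and Montel's theorem applies.
\end{proof}

For a family $M$ on $[-1,1]$, define the measure $\nu_M(J)=\int_{-1}^1\tr1_J(M(y))\,dy$. If $M(y)=yS$ with $S$ invertible, its density near $0$ is $\tr|S|^{-1}$. The next lemma says that an avoided crossing lowers this density somewhere, however many other eigenvalues are involved.

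\begin{lemma}\label{l.matrix}
For every $B\ge1$ there is $\kappa>0$ such that the following holds. Let $M=M_1\oplus\dots\oplus M_s$ be a family on $[-1,1]$, and let $S=S_1\oplus\dots\oplus S_s$ be symmetric and invertible, with
$$
\|S\|\le B,\qquad\tr|S|^{-1}\le B,\qquad\|M(0)\|+\sup_y\|M'(y)-S\|\le\kappa .
$$
Suppose that $S_1$ has eigenvalues of both signs, and that for every $y$ the eigenvalues of $M_1(y)$ are simple and at least $\gamma>0$ apart. Then there is a closed interval $J\subset J_B:=[-\frac1{2B},\frac1{2B}]$ with
$$
|J|\ge\kappa\gamma\qquad\text{and}\qquad\nu_M(J)\le(\tr|S|^{-1}-\kappa)|J| .
$$
\end{lemma}

\begin{proof}
The size of $S$ is at most $B^2$, and $\|S^{-1}\|\le B$. If the lemma fails, compactness therefore gives a \emph{bad sequence}. By this we mean families $M_k=\bigoplus_bM_{k,b}$ with fixed block sizes such that:
\begin{itemize}
\item $M_k(y)\to yS$ in $C^1([-1,1])$, where $\|S\|\le B$, $\rho:=\tr|S|^{-1}\le B$, and $S_1$ has eigenvalues of both signs;
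\item the eigenvalues of $M_{k,1}(y)$ are simple and at least $\gamma_k>0$ apart;
\item $\liminf\nu_{M_k}(J_k)/|J_k|\ge\rho$ for all closed intervals $J_k\subset J_B$ such that $\liminf|J_k|/\gamma_k>0$.
\end{itemize}
From a bad sequence we will construct another one with the same total size and more blocks. This cannot go on forever, which proves the lemma.

Let
$$
t_k=\min\Big\{\max_b\|M_{k,b}(y_b)-e\|:\ e\in\R,\ y_1,\dots,y_s\in[-1,1]\Big\},
$$
and let $e_k,y_{k,b}$ be minimizers. Then $\gamma_k/2\le t_k\to0$. Since $S_1$ is not scalar, $e_k$ and $y_{k,1}$ tend to $0$. Since $S$ is invertible, so do all $y_{k,b}$. Along a subsequence,
$$
\tilde M_{k,b}(y):=t_k^{-1}\big(M_{k,b}(y_{k,b}+t_ky)-e_k\big)\longrightarrow W_b+yS_b
$$
locally in $C^1$. By the minimality of $t_k$,
\begin{equation}\label{e.nonscalar}
\text{there are no $e,y_1,\dots,y_s$ such that $W_b+y_bS_b=e$ for all $b$.}
\end{equation}

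Put $\nu(J)=\int_\R\tr1_J(W+yS)\,dy$. As $\|\tilde M_{k,b}(y)-yS_b\|\le1+o(1)|y|$, eigenvalues in a bounded set occur only for bounded $y$. Hence, for every nondegenerate compact interval $J$,
$$
\nu(J)\ge\limsup t_k^{-1}\nu_{M_k}(e_k+t_kJ)\ge\rho|J| .
$$
On the other hand, apply Rellich's theorem to $S+y^{-1}W$. For large $|y|$, the eigenvalues of $W+yS$ have the form $s_jy+c_j+O(1/|y|)$, where the $s_j$ are the eigenvalues of $S$ and $c_j$ is the same at $+\infty$ and $-\infty$. Therefore $\nu([-R,R])=2R\rho+o(1)$ as $R\to\infty$. The two facts together show that $\nu$ is exactly $\rho$ times Lebesgue measure.

Enumerate the eigenvalues of the blocks $W_b+yS_b$ by analytic functions $\lambda_j$ on $\R$. By what we just proved, $|\lambda_j'|\ge1/\rho$. So each $\lambda_j$ is a diffeomorphism of $\R$, and
\begin{equation}\label{e.slopes}
\sum_j|\lambda_j'(\lambda_j^{-1}(e))|^{-1}=\rho\qquad\text{for every }e .
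\end{equation}
The first block has an increasing and a decreasing $\lambda_j$. They cross at some level $e_*$.

For every pair $(b,y_*)$ such that $e_*$ is an eigenvalue of $W_b+y_*S_b$, apply Lemma~\ref{l.red} to $\tilde M_{k,b}(y_*+y)-e_*$, along a subsequence and with $U_k$ onto the range of $\Pi_k(0)$. Let $\hat M_k$ be the direct sum of the resulting families, starting with the one that contains the crossing, and let $\hat S$ be the direct sum of their limiting derivatives. The eigenvalues of $\hat S$ are the slopes in \eqref{e.slopes} at $e=e_*$. Thus $\|\hat S\|\le B$, $\tr|\hat S|^{-1}=\rho$, and $\hat S_1$ has eigenvalues of both signs.

If $\delta_k\to0$ slowly enough, then $\delta_k^{-1}\hat M_k(\delta_ky)\to y\hat S$ in $C^1([-1,1])$ by \eqref{e.red}. If $\tilde M_{k,b}(y)$ has an eigenvalue in $e_*+\delta_kJ_B$, then $y$ is within $o(1)$ of one of the $y_*$, and hence within $\delta_k$ of it, by \eqref{e.red} and $\|\hat S^{-1}\|\le B$. So the measure associated with the new family is
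$$
J\mapsto(t_k\delta_k)^{-1}\nu_{M_k}(e_k+t_ke_*+t_k\delta_kJ),\qquad J\subset J_B .
$$
The new sequence is therefore bad, with separation $\gamma_k/(t_k\delta_k)$. Each $\lambda_j$ takes the value $e_*$ exactly once, so each old block has been replaced by blocks of the same total size. By \eqref{e.nonscalar}, at least one block has been split.
\end{proof}

\subsection{Rescaling at a Regular Energy}

Fix $B$ and $E_0$ as in Proposition~\ref{p.descent}, and a set $K$ as in the definition of regularity. Write $\rho=N'(E_0)$ and $L_0=L(E_0)$. Constants may now depend on these data. Uniform differentiability gives
\begin{equation}\label{e.max}
dN([E-t,E+t])\le Ct\qquad(E\in K,\ t>0).
\end{equation}
Hence, by Lemma~\ref{l.count} and \eqref{e.cut}, for every denominator $q$,
\begin{equation}\label{e.few}
N_\Lambda(x,E+t/q)-N_\Lambda(x,E-t/q)\le Ct(1+|\Lambda|/q)\qquad(E\in K,\ t\ge1).
\end{equation}

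Consider sequences $(q_k,x_k,E_k)$, where $q_k\to\infty$ are denominators, $x_k\in\T$, and $K\ni E_k\to E_0$. We usually write $q$ for $q_k$. Set
$$
A_{k,\Lambda}(y)=q\,(H_{x_k+y/q,\Lambda}-E_k),\qquad y\in\R .
$$
Then $\|A_{k,\Lambda}'\|\le B$. Since $f'$ is uniformly continuous, $\|A_{k,\Lambda}'(y)-A_{k,\Lambda}'(0)\|\to0$ locally uniformly in $y$. This is our only use of the continuity of $f'$. We call a quantity \emph{negligible} if it is $O(e^{-cq})$ for some $c>0$.

\begin{lemma}\label{l.decay}
Given $R\ge1$ and $0<\varepsilon\le1$, there is $c>0$ such that the following holds for large $k$, all $y$, all finite or infinite intervals $\Lambda\subset\Lambda'$, and all Lipschitz $\varphi$ supported in $[-R,R]$.

{\rm (a)} If $|n-m|\ge\varepsilon q$, then $|\varphi(A_{k,\Lambda}(y))(n,m)|\le e^{-cq}\Lip\varphi$.

{\rm (b)} If $n\in\Lambda$ and $\dist(n,\Lambda'\setminus\Lambda)\ge\varepsilon q$, then
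$$
|\varphi(A_{k,\Lambda}(y))(n,n)-\varphi(A_{k,\Lambda'}(y))(n,n)|\le e^{-cq}\Lip\varphi .
$$
\end{lemma}

\begin{proof}
All estimates are uniform in the phase, which we omit. Let $z_k=E_k+i/q$, and let $\Delta$ be an interval of length $q$. By Lemma~\ref{l.count},
$$
|N_\Delta(t)-qN(t)|\le3+q\,dN([t-3B/q,t+3B/q]),
$$
and the left side vanishes outside a fixed compact set. Integrating by parts and using \eqref{e.max}, we get
$$
\big|\log|P_\Delta(z_k)|-qL(z_k)\big|\le C\log q+C\int\frac{dN(t)}{|t-z_k|}\le C\log q .
$$
Also, $L(z_k)\ge L(E_k)=L_0-o(1)$.

Now let $z=E+i\eta$ with $|E-E_k|\le R/q$ and $\eta=e^{-\tau q}$, where $\tau>0$ is a small constant. Compare $P_\Delta(z)$ with $P_\Delta(z_k)$ factor by factor. By \eqref{e.few}, at most $C_R$ eigenvalues lie within $4R/q$ of $E_k$, and each lowers the logarithm by at most $\tau q+C_R$. Any other eigenvalue $t$ lowers it by at most $4R/(q|t-E_k|)$, and by \eqref{e.few} these terms add up to $O(\log q)$. Thus
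$$
\log|P_\Delta(z)|\ge(L_0-C_R\tau-o(1))\,q .
$$

Split $\Delta$ into adjacent intervals $\Delta',\Delta''$ with $|\Delta'|=\lfloor\varepsilon q/2\rfloor$. Then $P_\Delta=P_{\Delta'}P_{\Delta''}(1-g'g'')$, where $g',g''$ are diagonal resolvent entries, of modulus at most $1/\eta$. Since $|P_{\Delta''}(E+i\eta)|$ increases with $\eta$, Proposition~\ref{p.thouless} gives $\log|P_{\Delta''}(z)|\le|\Delta''|L_0+o(q)$. Hence, for every interval $\Delta'$ of length $\lfloor\varepsilon q/2\rfloor$,
$$
\log|P_{\Delta'}(z)|\ge(\varepsilon L_0/2-C_R\tau-o(1))\,q .
$$

Let $G_\Lambda=(H_\Lambda-z)^{-1}$. The entry of $G_{\Delta'}$ between the two ends of $\Delta'$ is $\pm1/P_{\Delta'}(z)$. If $\Delta'$ lies strictly between $n$ and $m$, two applications of the resolvent identity therefore give
$$
|G_\Lambda(n,m)|\le\eta^{-2}|P_{\Delta'}(z)|^{-1}\le e^{-\varepsilon L_0q/4},
$$
provided $\tau$ is small. One more application bounds $G_\Lambda(n,n)-G_{\Lambda'}(n,n)$ in the situation of (b).

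Finally, integrate $\pi^{-1}\operatorname{Im}G_\Lambda$ against $\varphi(q(E-E_k))\,dE$. This proves (a) and (b) for the convolution of $\varphi$ with the Poisson kernel of width $q\eta$, which differs from $\varphi$ by at most $C_R(q\eta)^{1/2}\Lip\varphi$ in the uniform norm.
\end{proof}

A \emph{box} is a sequence of finite intervals $\Lambda=\Lambda_k$ whose endpoints, divided by $q_k$, converge to real numbers $a<b$. For a box, or for $\Lambda=\Z$, define measures $m^y_{k,\Lambda}$ on the plane of rescaled positions and energies $(h,e)$ by
$$
\int g(h)\varphi(e)\,dm^y_{k,\Lambda}=\sum_{n\in\Lambda}g(n/q)\,\varphi(A_{k,\Lambda}(y))(n,n).
$$
For a box, these measures are locally uniformly bounded by \eqref{e.few}. They are also equicontinuous in $y$, because for $\varphi\in C_c^\infty$ the matrices $\varphi(A_{k,\Lambda}(y))$ have bounded rank and are uniformly Lipschitz in $y$. So a subsequence converges vaguely, locally uniformly in $y$, to measures $m^y_\Lambda$. By Lemma~\ref{l.decay}(b), the same is true for $\Lambda=\Z$, and the limit $m^y=m^y_\Z$ agrees with $m^y_\Lambda$ on $\{a<h<b\}$.

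\begin{lemma}\label{l.local}
Let $\Lambda$ be a box for which $m^y_{k,\Lambda}\to m^y_\Lambda$, and let $(h_0,y_0,e_0)\in\R^3$. Then $r=m_\Lambda^{y_0}(\{(h_0,e_0)\})$ is an integer. For small $\varepsilon,\delta>0$ there are, along a subsequence, $r\times r$ families $M_k$ as in Lemma~\ref{l.red}, with $\|S\|\le B$, such that the following holds uniformly for $|y|\le\delta$.

{\rm (a)} The measure $m_\Lambda^{y_0+y}$ vanishes on $\{0<|h-h_0|\le\varepsilon,\ |e-e_0|\le\delta\}$.

{\rm (b)} For Lipschitz $\varphi$ supported in $[-\delta,\delta]$,
$$
\sum_{|n/q-h_0|\le\varepsilon}\varphi(A_{k,\Lambda}(y_0+y)-e_0)(n,n)=\tr\varphi(M_k(y))+O(e^{-cq})\Lip\varphi .
$$

{\rm (c)} The eigenvalues of $M_k(y)$ are simple and at least $e^{-o(q)}$ apart.

\noindent If $r=0$, no subsequence is needed.
\end{lemma}

\begin{proof}
Write $A(y)=A_{k,\Lambda}(y_0+y)-e_0$, and omit $k$ elsewhere too. The $e$-marginal of $m_\Lambda^{y_0}$ is a limit of counting measures, hence discrete. So for some $d>0$ we are in the situation preceding Lemma~\ref{l.red}. For small $|y|$, the matrices $\Pi$ and $A\Pi$ are fixed compactly supported Lipschitz functions of $A$, so Lemma~\ref{l.decay}(a) applies to them. We have $\Pi(n,n)=\sum_m|\Pi(n,m)|^2$ and $|\Pi(n,m)|^2\le\Pi(n,n)\Pi(m,m)$. Thus, for every fixed $\theta>0$,
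\begin{equation}\label{e.quant}
\sum_{|m-n|\le\theta q}\Pi(m,m)\le\tfrac12\quad\Longrightarrow\quad\Pi(n,n)\text{ is negligible}.
\end{equation}

Let $\mu=m_\Lambda^{y_0}(\,\cdot\times\{e_0\})$, the limit of $\sum_n\Pi(0)(n,n)\delta_{n/q}$. By \eqref{e.quant}, $\mu$ vanishes near every point of mass less than $1/2$. So $\mu$ has finite support, and we take $\varepsilon$ so small that $\mu$ vanishes on $\{0<|h-h_0|\le3\varepsilon\}$. The trace norm of $\Pi(y)-\Pi(0)$ is at most $C\delta\le1/4$ if $\delta$ is small. Hence, for every fixed $\varepsilon'>0$, \eqref{e.quant} shows that $\Pi(y)(n,n)$ is negligible for $\varepsilon'\le|n/q-h_0|\le2\varepsilon$. This proves (a).

Let $\chi$ be the indicator function of $\{|n/q-h_0|\le\varepsilon\}$. By the last bound and Lemma~\ref{l.decay}(a), $[\chi,\Pi]$ and $[\chi,A\Pi]$ are negligible. So $\chi\Pi(y)\chi$ is negligibly close to its spectral projection $Q(y)$ for $[1/2,1]$. The rank of $Q(y)$ is independent of $y$ by continuity, and equals $\mu(\{h_0\})=r$ for large $k$. Apply Lemma~\ref{l.red}, along a subsequence, with an isometry $U$ onto the range of $Q(0)$. Up to negligible errors, we obtain successively
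$$
\chi V=V,\qquad VV^*=Q=\chi\Pi,\qquad AV=\chi\Pi AV=VM .
$$
Applying the last identity to the eigenvectors of $M$ gives $\varphi(A)V=V\varphi(M)+O(e^{-cq})\Lip\varphi$. Since $\varphi(A)=\Pi\varphi(A)$, (b) follows.

For (c) we use a Wronskian argument, as in \cite{FSW}. Since $h_0$ is isolated in the support of $\mu$, there are intervals $\Delta$ of length $o(q)$ with $\|1_{\Lambda\setminus\Delta}U\|\to0$. By \eqref{e.red}, $\|1_{\Lambda\setminus\Delta}V(y)\|\le1/2$ if $\delta$ is small. Suppose two eigenvalues of $M(y)$ differ by $\gamma$, where $0\le\gamma\le1$. Then the range of $V(y)$ contains orthonormal vectors $\psi_1,\psi_2$ with $\|(H_\Lambda-E)\psi_i\|\le\gamma'$ for a common $E$, where $\gamma'-\gamma$ is negligible. Summing from an end of $\Lambda$, we see that their Wronskian is at most $2\gamma'$ in modulus everywhere. So some unit vector $\psi$ in their span is at most $\sqrt{2\gamma'}$ in modulus on the first two sites of $\Delta$. The recursion then gives
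$$
1/2\le\|1_\Delta\psi\|\le C^{|\Delta|}\sqrt{\gamma'} .
$$
Hence $\gamma'\ge e^{-o(q)}$, and the same follows for $\gamma$.
\end{proof}

By Lemmas~\ref{l.red} and \ref{l.local} and Rellich's theorem, $m_\Lambda^y$ is, near any $(h_0,y_0,e_0)$, a finite sum of unit masses at points $(h_0,\lambda(y))$ with $\lambda$ analytic. The slopes $\lambda'(y_0)$ are the eigenvalues of $S$, so they are bounded by $B$. These germs and their multiplicities are determined by the measures. Having bounded slopes, they cannot escape to infinity at a finite $y$, and so they continue analytically to all of $\R$. Thus
$$
m^y_\Lambda=\sum_i\delta_{(h_i,\lambda_i(y))}\qquad(y\in\R)
$$
for a locally finite family of pairs $(h_i,\lambda_i)$, with $\lambda_i$ real-analytic on $\R$ and $|\lambda_i'|\le B$. We call these pairs \emph{branches}, and $h_i$ the \emph{position} of the branch. Exhausting $\R$ by boxes, we get the same description of $m^y$.

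Next, consider the lattices
$$
\Gamma_k=\{(n/q,\,-q(n\alpha+l)):n,l\in\Z\}
$$
in the $(h,y)$-plane. They have covolume one and no nonzero point in $[-\frac12,\frac12]^2$, so a subsequence converges to a lattice $\Gamma$ of covolume one.

\begin{defi}
A \emph{blow-up} is a sequence $(q_k,x_k,E_k)$ as above along which $m^y_{k,\Z}$ and $\Gamma_k$ converge. Its branches are those of $m^y$.
\end{defi}

\begin{lemma}\label{l.branches}
The family of branches of a blow-up is invariant under translation by $\Gamma$. Every branch satisfies $1/\rho\le|\lambda_i'|\le B$, and for every $e\in\R$,
\begin{equation}\label{e.sum}
\sum_{i\bmod\Gamma}|\lambda_i'(\lambda_i^{-1}(e))|^{-1}=\rho .
\end{equation}
\end{lemma}

\begin{proof}
Let $0\le\varphi\in C_c(\R)$ and $F_k(t)=\varphi(q(H_{x_k+t}-E_k))(0,0)$. Then $\varphi(A_{k,\Z}(y))(n,n)=F_k(y/q+n\alpha)$, which gives the invariance. It also gives, for bounded Borel functions $g$ of compact support,
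\begin{equation}\label{e.unfold}
\iint g(h,y)\varphi(e)\,dm^y_{k,\Z}\,dy=q\int_\T F_k(t)\sum_{v\in\Gamma_k}g((0,qt)+v)\,dt .
\end{equation}
By the choice of $K$,
$$
q\int_\T F_k(t)\,dt=q\int\varphi(q(E-E_k))\,dN(E)\longrightarrow\rho\int\varphi(e)\,de .
$$
If $0\le g\le1$ is continuous with small support, the sum in \eqref{e.unfold} is at most $1$. So $\int g(h_i,y)\varphi(\lambda_i(y))\,dy\le\rho\int\varphi$ for all $\varphi$, which forces $|\lambda_i'|\ge1/\rho$. If instead $g$ is continuous and its $\Gamma$-translates add up to $1$, then the sum in \eqref{e.unfold} tends to $1$ uniformly. A change of variables now gives \eqref{e.sum} for almost every $e$, and hence for all $e$ by continuity.
\end{proof}

\subsection{Collisions of Branches}

By Lemma~\ref{l.branches}, each branch of a blow-up is an increasing or a decreasing diffeomorphism of $\R$. For each level $e$, the points $\xi_i(e)=(h_i,\lambda_i^{-1}(e))$ form a locally finite $\Gamma$-periodic family. We call $\lambda_i^{-1}(e)$ a \emph{height} at level $e$. For a rectangle $\mathcal R$, let $s_e(\mathcal R)$ be the number of increasing branches with $\xi_i(e)\in\mathcal R$, minus the number of decreasing ones.

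\begin{lemma}\label{l.flow}
Fix a blow-up and a box $\Lambda$ whose limits $a,b$ are not positions of branches. Let $e_k\to e$, $u_k\to u$ and $v_k\to v$, where $u<v$ are not heights at level $e$. Then, for large $k$,
$$
N_\Lambda\Big(x_k+\frac{u_k}q,E_k+\frac{e_k}q\Big)-N_\Lambda\Big(x_k+\frac{v_k}q,E_k+\frac{e_k}q\Big)=s_e([a,b]\times[u,v])+O(1),
$$
with an absolute implied constant.
\end{lemma}

\begin{proof}
We may pass to subsequences, and so assume that the measures converge for all boxes below. The branches of $m_\Lambda^y$ are the branches of the blow-up with position in $(a,b)$, together with some edge branches with position $a$ or $b$.

Enlarge $\Lambda$ to $\Lambda'=\Lambda_1\cup\Lambda\cup\Lambda_2$ by adding $q$ sites on each side. By Lemma~\ref{l.decay}(b), the measures $m^y_{\Lambda_1}+m^y_\Lambda+m^y_{\Lambda_2}$ and $m^y_{\Lambda'}$ agree off the lines $h=a$ and $h=b$, and the second has no mass on these lines. By \eqref{e.cut}, their masses over any bounded energy interval differ by at most $4$. So there are at most four edge branches.

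The eigenvalues of $A_{k,\Lambda}(y)$ are continuous in $y$ and converge to the values of the branches, locally uniformly and with multiplicity. Divide $[u,v]$ into intervals on each of which some level is attained by no branch, and count eigenvalues from that level. We find that the left side is the signed number of branches crossing the level $e$, up to a bounded error for each edge branch.
\end{proof}

\begin{lemma}\label{l.signs}
Every blow-up has both increasing and decreasing branches.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l.flow} with $e_k=0$ to a square of integer side $\ell$ in general position, taking $|\Lambda|=\ell q$. By Lemma~\ref{l.count}, \eqref{e.cut} and \eqref{e.max}, $N_\Lambda(x,E_k)=\ell qN(E_k)+O(\ell)$ for all $x$. So $s_0$ of the square is $O(\ell)$. By periodicity, it also equals $s\ell^2+O(\ell)$, where $s$ is the signed number of branches modulo $\Gamma$. Thus $s=0$. Branches exist by \eqref{e.sum}, since $\rho>0$.
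\end{proof}

An increasing and a decreasing branch always cross, but we need a pair with the same position. This is the only step in which the arithmetic of $\alpha$ matters.

\begin{lemma}\label{l.collision}
Some blow-up has an increasing and a decreasing branch with the same position.
\end{lemma}

\begin{proof}
We claim that for every $\varepsilon>0$ there is a blow-up with an increasing branch $(h_+,\lambda_+)$ and a decreasing branch $(h_-,\lambda_-)$ such that
\begin{equation}\label{e.near}
|h_+-h_-|<\varepsilon,\qquad|\lambda_+^{-1}(0)-\lambda_-^{-1}(0)|\le1 .
\end{equation}
Note that, since $E_0$ is a density point of $K$, for every $e$ there are energies
\begin{equation}\label{e.recenter}
E_k'\in K\quad\text{with}\quad q_k(E_k'-E_0)\to e .
\end{equation}

\emph{Case 1: the ratios $q^+/q$ are bounded.} Take any blow-up with $E_k=E_0$. We have $|n||n\alpha+l|\ge c>0$ for $n\ne0$, so $\Gamma$ has no nonzero vector on the $y$-axis. Its projection to the $h$-axis is therefore dense. By Lemma~\ref{l.signs} and $\Gamma$-invariance, there are branches of opposite slopes with $|h_+-h_-|<\varepsilon$. The functions $\lambda_\pm$ cross at some level $e$. Replacing $E_k$ by $E_k'$ from \eqref{e.recenter} moves this level to $0$ and gives \eqref{e.near}.

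\emph{Case 2: there are denominators $q=q_k$ with $q^+/q\to\infty$.} Let $\omega=q\alpha-p$. Replacing $\alpha$ by $-\alpha$ only reflects $\Z$, so we may assume along a subsequence that $\omega>0$. Then $q\omega\to0$ and $q^+\omega\to1$. We will see that heights at the scale $q$ become positions at the scale $q^+$.

Pass to a subsequence such that $(q_k,0,E_0)$ is a blow-up. Its lattice contains $(1,0)$, so the projection of the lattice to the $y$-axis is discrete. Modulo this projection there are only finitely many functions $\lambda_i^{-1}$. By Lemma~\ref{l.signs}, an increasing and a decreasing $\lambda_i$ take a common value $e_*$ at some $y_*$. Choose $0<\theta<\varepsilon/4$ such that $y_*$ is the only height at level $e_*$ in $[y_*-\theta,y_*+\theta]$, and fix $e$ slightly larger than $e_*$. At level $e$, the numbers $y_*$ and $y_*\pm\theta$ are not heights. There are heights in $(y_*,y_*+\theta)$, all from increasing branches, and there are heights in $(y_*-\theta,y_*)$, all from decreasing branches. Fix $a$ that is not a position. For every integer $\ell\ge1$,
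\begin{equation}\label{e.strips}
s_e([a,a+\ell]\times[y_*,y_*+\theta])\ge\ell,\qquad s_e([a,a+\ell]\times[y_*-\theta,y_*])\le-\ell .
\end{equation}

Take $E_k'$ as in \eqref{e.recenter}, and pass to a subsequence such that $(q_k^+,0,E_k')$ is a second blow-up. Denote its signed counts by $s'$. Its lattice contains $\lim(q/q^+,-q^+\omega)=(0,-1)$. Let $[u,v]$ be either of the two height intervals in \eqref{e.strips}. Move $u$ and $v$ slightly so that they are not positions in the second blow-up; this does not affect \eqref{e.strips}. Fix $t$ that is not a height at level $0$ in the second blow-up, and put $x=t/q^+$.

Choose multiples $n_u,n_v$ of $q$ with $n_u/q^+\to u$ and $n_v/q^+\to v$. Modulo $1$, we have $n_u\alpha=n_u\omega/q$, where $n_u\omega\to u$, and likewise for $v$. Put
$$
\Lambda=\lfloor aq\rfloor+[0,\ell q),\qquad\Lambda'=\lfloor aq\rfloor+[n_u,n_v).
$$
Then $\Lambda'\cup(\Lambda+n_v)$ and $(\Lambda+n_u)\cup(\Lambda'+\ell q)$ are two partitions of the same interval. By \eqref{e.cut}, at the energy $E_k'$,
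$$
N_{\Lambda'}(x)-N_{\Lambda'}(x+\ell\omega)=N_\Lambda(x+n_u\omega/q)-N_\Lambda(x+n_v\omega/q)+O(1).
$$
Apply Lemma~\ref{l.flow} to the left side in the second blow-up, and to the right side in the first. This gives
$$
s_0'([u,v]\times[t,t+\ell])=s_e([a,a+\ell]\times[u,v])+O(1),
$$
with an absolute constant. Taking $\ell$ large in \eqref{e.strips}, we find an increasing and a decreasing branch of the second blow-up with positions within $2\theta$ of $y_*$. Translating one of them by a multiple of $(0,1)$ gives \eqref{e.near}. The claim is proved.

Now take blow-ups satisfying \eqref{e.near} with $\varepsilon=1/j$. Replacing $x_k$ by $x_k+\lfloor h_+q\rfloor\alpha+\lambda_+^{-1}(0)/q$, we may assume that $h_+=0$ and $\lambda_+(0)=0$ in each of them. By a diagonal argument, along a subsequence of $j$ their limit measures converge to the limit measures $m^y$ of a blow-up. By \eqref{e.near} and the bounds on the slopes, we may assume that the functions $\lambda_\pm$ converge to a strictly increasing $\bar\lambda_+$ and a strictly decreasing $\bar\lambda_-$. Then $m^y$ has atoms at $(0,\bar\lambda_\pm(y))$ for every $y$. There are only countably many branches, so some branch with position $0$ agrees with $\bar\lambda_+$ at two points, and is therefore increasing. In the same way, some branch with position $0$ is decreasing.
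\end{proof}

\subsection{Lowering the Density of States}

\begin{proof}[Proof of Proposition~\ref{p.descent}]
Let $\kappa$ be given by Lemma~\ref{l.matrix}. Take the blow-up of Lemma~\ref{l.collision}, and let $e_*$ be the level at which the two branches cross. Choose a fundamental parallelogram of $\Gamma$ whose boundary avoids the points $\xi_i(e_*)$. Let $\zeta_1,\dots,\zeta_s$ be the distinct such points inside it, with $\zeta_1$ representing the crossing. A small compact neighborhood $\Omega$ of the parallelogram contains no further such points, and $\Omega+\Gamma_k=\R^2$ for large $k$.

Apply Lemma~\ref{l.local} at each $(\zeta_b,e_*)$, using a box whose limiting interval contains the $h$-projection of $\Omega$ well inside. Let $M_k$ and $S$ be the direct sums of the resulting families and matrices. The eigenvalues of $S$ are the slopes in \eqref{e.sum}. So $\|S\|\le B$, $\tr|S|^{-1}=\rho\le B$, and $S_1$ has eigenvalues of both signs. By \eqref{e.red}, we can take $\delta$ so small that
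\begin{equation}\label{e.lin}
\|M_k(y)-yS\|\le|y|/(4B)+o(1)\qquad(|y|\le\delta).
\end{equation}

At every other point of $\Omega$, Lemma~\ref{l.local} holds with $r=0$. Cover $\Omega$ by the rectangles that the lemma provides around $\zeta_1,\dots,\zeta_s$ and around finitely many other points. Use \eqref{e.unfold} with $g$ the sum of their indicator functions, so that the sum over $\Gamma_k$ is at least $1$. By Lemmas~\ref{l.decay}(b) and \ref{l.local}(b), there is $0<\delta'\le\delta$ such that, for all Lipschitz $\varphi\ge0$ supported in $[-\delta',\delta']$,
\begin{equation}\label{e.compare}
q\int\varphi(q(E-E_k)-e_*)\,dN(E)\le\int_{-\delta}^\delta\tr\varphi(M_k(y))\,dy+O(e^{-cq})\Lip\varphi .
\end{equation}

Fix a small $\delta_1\in(0,\delta']$. By \eqref{e.red} and Lemma~\ref{l.local}(c), Lemma~\ref{l.matrix} applies for large $k$ to $\delta_1^{-1}M_k(\delta_1y)$, with $\gamma=e^{-o(q)}$. By \eqref{e.lin}, $M_k(y)$ has no eigenvalue in $\delta_1J_B$ when $\delta_1\le|y|\le\delta$. We obtain intervals $J_k\subset[-\delta',\delta']$ with
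$$
|J_k|\ge e^{-o(q)},\qquad\int_{-\delta}^\delta\tr1_{J_k}(M_k(y))\,dy\le(\rho-\kappa)|J_k| .
$$
Let $J_k'$ be the concentric interval of length $(1-1/q)|J_k|$. Apply \eqref{e.compare} with $1_{J_k'}\le\varphi\le1_{J_k}$ and $\Lip\varphi=2q/|J_k|\le e^{o(q)}$. The intervals $I_k=E_k+(e_*+J_k')/q$ then satisfy
\begin{equation}\label{e.drop}
|I_k|\ge e^{-o(q)},\qquad\int_{I_k}N'(E)\,dE\le dN(I_k)\le(\rho-\kappa+o(1))|I_k| .
\end{equation}
So $N'\le\rho-\kappa/2$ on a proportion of $I_k$ that stays bounded away from zero.

It remains to check that $L>0$ on most of $I_k$. Choose $R$ such that $I_k$ lies within $R/q$ of $E_k$, and put
$$
w(t)=\frac1{|I_k|}\int_{I_k}\log|t-E|\,dE-\log|t-E_k| .
$$
For $|t-E_k|\le2R/q$, we have $w(t)\ge-o(q)$ by \eqref{e.drop}, and these $t$ have $dN$-measure $O(1/q)$. For other $t$, we have $w(t)\ge-2R/(q|t-E_k|)$. By \eqref{e.max}, $\int w\,dN\ge-o(1)$. By the Thouless formula, the mean of $L$ over $I_k$ is therefore at least $L(E_k)-o(1)=L_0-o(1)$. By upper semicontinuity, $L\le L_0+o(1)$ on $I_k$. Hence $L>0$ on a proportion $1-o(1)$ of $I_k$.

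For large $k$, the set of $E\in I_k$ with $L(E)>0$ and $N'(E)\le\rho-\kappa/2$ thus has positive measure, and so it contains a regular energy. The intervals $I_k$ shrink to $E_0$. This proves the proposition, and with it Theorem~\ref{t.main}.
\end{proof}

\section{Lipschitz Sampling Functions}\label{sec.4}

We now show that continuity of $f'$ cannot be weakened to boundedness. As in \cite{ADZ}, we pass through rational frequencies $p/q$ and close gaps by $1/q$-periodic perturbations supported on short intervals. To keep the Lipschitz constants bounded, we arrange that the gaps to be closed are exponentially small, and we flatten the sampling function before perturbing it.

For $\alpha=p/q$, the spectrum of $H_x$ consists of $q$ bands, which are continuous and $1/q$-periodic in $x$. Throughout this section, $I=[-1,1]$.

\begin{defi}
A pair $(p/q,f)$ \emph{sweeps} $I$ if for every $E\in I$ there are phases $x_1,x_2$ such that $E\notin\sigma(H_{x_1})\cup\sigma(H_{x_2})$ and the numbers of bands below $E$ at $x_1$ and at $x_2$ are different.
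\end{defi}

If $(p/q,f)$ sweeps $I$, then $I\subset\Sigma$ by the continuity of the bands.

\begin{lemma}\label{l.sweep}
Suppose that $(p/q,f)$ sweeps $I$ and $\Lip f<B$, where $B>1$. If $p'q-pq'=1$ and $q'$ is large enough, then there is $\tilde f$ with $\Lip\tilde f<B$ and $\|\tilde f-f\|_\infty\le2B/q'$ such that $(p'/q',\tilde f)$ sweeps $I$.
\end{lemma}

\begin{proof}
Let $H_x$ and $\hat H_x$ be the operators associated with $(p/q,f)$ and $(p'/q',f)$. By compactness, there are $d>0$ and a compact interval $I'$, containing $I$ in its interior, such that every $E\in I'$ has phases $0\le x_1<x_2\le1$ as in the definition with $\dist(E,\sigma(H_{x_i}))\ge d$. Put $\theta=d/(2B)$; then $x_2-x_1>2\theta$.

The potential of $\hat H_x$ is $f(s_n+np/q)$, where $s_n=x+n/(qq')$ varies slowly. Where $|s_n-x_i|\le\theta$, it differs from the potential of $H_{x_i}$ by at most $d/2$. These stretches have length proportional to $q'$, and by the Combes--Thomas estimate, bounded solutions at energy $E$ decay exponentially into them. We claim that for some $c>0$, with $\gamma=e^{-cq'}$ and $q'$ large:
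\begin{itemize}
\item[(i)] every band of every $\hat H_x$ meets $I'$ in a set of length at most $\gamma$;
\item[(ii)] every $E\in I$ is within $\gamma$ of $\sigma(\hat H_x)$ for some $x$.
\end{itemize}

For (i), let $E\in I'$ be interior to a band, and let $u(n+q')=e^{i\vartheta}u(n)$ be a Bloch solution, normalized in $\ell^2$ over a period. Then $|dE/d\vartheta|=2|\operatorname{Im}(\overline{u(n)}u(n+1))|$ for every $n$. This is exponentially small, as we see by taking $n$ in the middle of one of the stretches. Since $\vartheta$ runs over $[0,\pi]$ in each band, (i) follows.

For (ii), let $D_x$ be obtained from $\hat H_x$ by replacing $s_n$ with the nearest point of $[x_1,x_2]$. Then $D_x$ agrees with $H_{x_1}$ far to the left and with $H_{x_2}$ far to the right, so $E$ is not in its essential spectrum. Moreover, $D_{1/q'}$ is the translate of $D_0$ by $q$ sites. Suppose that $E\notin\sigma(D_x)$ for all $0\le x\le1/q'$, and let $\Pi_x$ be the spectral projection of $D_x$ below $E$. As $D_x-D_0$ has finite support, $\Pi_x-\Pi_0$ is trace class. Its trace is continuous in $x$ and integer-valued, hence zero. But
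$$
\tr(\Pi_{1/q'}-\Pi_0)=\sum_n\big(\Pi_0(n+q,n+q)-\Pi_0(n,n)\big)
$$
telescopes to the difference of the numbers of bands below $E$ at $x_2$ and at $x_1$, which is not zero. So some $D_x$ has a normalized eigenfunction $u$ with eigenvalue $E$. By the Combes--Thomas estimate, its norm on $\{n:s_n\notin[x_1,x_2]\}$ is exponentially small. Hence $\|(\hat H_x-E)u\|\le\gamma$, proving (ii).

Let $b_j(x)$ be the left end of the $j$-th band of $\hat H_x$. Choose a set $X\subset\T$ of at most $2q'^2$ points, invariant under translation by $1/q'$, that contains a maximum point and a minimum point of each $b_j$. Put $\tau=q'^{-3}$. Let $\phi:\T\to\T$ be a continuous monotone map of degree one that commutes with translation by $1/q'$, collapses an interval of length $\tau$ onto each point of $X$, has constant slope elsewhere, and is within $1/q'$ of the identity. Its slope is at most $(1-2/q')^{-1}$. Let $g$ be a $1/q'$-periodic function with $\Lip g=1$ that vanishes off the collapsed intervals and has range $[-\tau/4,\tau/4]$ on each of them. Set
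$$
\tilde f=f\circ\phi+g .
$$
The two summands vary on disjoint sets, so $\Lip\tilde f<B$ for large $q'$. Also, $\|\tilde f-f\|_\infty\le2B/q'$.

The operator associated with $(p'/q',\tilde f)$ at the phase $x$ is $\hat H_{\phi(x)}+g(x)$. So the new family contains $\hat H_\xi+t$ for all $\xi\in X$ and $|t|\le\tau/4$. Let $E\in I$. By (i) and (ii), there is $j$ with $\max b_j\ge E-2\gamma$ and $\min b_j\le E+\gamma$. Let $\xi_+,\xi_-\in X$ be a maximum and a minimum point of $b_j$. By (i), the $j$-th band at $\xi_-$ is contained in $(-\infty,E+2\gamma]$. Since $q'\gamma$ is much smaller than $\tau$, (i) also lets us choose $t_\pm\in[\tau/8,\tau/4]$ with $E\notin\sigma(\hat H_{\xi_\pm}\pm t_\pm)$. The $j$-th band lies above $E$ for the first of these operators and below $E$ for the second. Thus $(p'/q',\tilde f)$ sweeps $I$.
\end{proof}

\begin{theorem}\label{t.lip}
For a dense set of irrational $\alpha$, there is a Lipschitz function $f:\T\to\R$ such that $[-1,1]\subset\Sigma$ and $L(E)>0$ for almost every $E\in[-1,1]$.
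\end{theorem}

\begin{proof}
Start with any rational $\alpha_0=p/q$ and $f_0(x)=4\cos(2\pi qx)$. The potentials are constant in $n$, so this pair sweeps $I$. Fix $B>\Lip f_0$. Lemma~\ref{l.sweep} gives pairs $(\alpha_n,f_n)$ that sweep $I$, with $\Lip f_n<B$ and with the denominator of $\alpha_n$ larger than $n$. Each pair can be chosen as close to the previous one in $\T\times C(\T,\R)$ as we wish.

For each of these pairs, every $E\in I$ lies outside $\sigma(H_x)$ for a nonempty open set of $x$, so $\sup_m\int\|\Phi_m(E,x)\|\,dx=\infty$. By the compactness of $I$, there is a closed ball $\mathcal B_n$ around $(\alpha_n,f_n)$ on which
$$
\sup_m\int_\T\|\Phi_m(E,x)\|\,dx>n\qquad\text{for all }E\in I .
$$
We choose the pairs and the balls inductively so that the balls are nested, their radii tend to zero, and $\mathcal B_n$ contains no rational frequency with denominator at most $n$.

The limit $(\alpha,f)$ has $\Lip f\le B$, and $\alpha$ is irrational and as close to $\alpha_0$ as we wish. Since $E\notin\Sigma$ is an open condition, $I\subset\Sigma$. By Proposition~\ref{p.kotani}(b), $L>0$ almost everywhere on $I$.
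\end{proof}

The frequencies produced by this construction are very well approximated by rationals. This leaves a natural question: does Theorem~\ref{t.main} hold for Lipschitz sampling functions when $\alpha$ is Diophantine?

\end{document}
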